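\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\Gbar}{\overline\Gamma}
\newcommand{\Ut}{\widetilde U}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
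\newtheorem{example}[theorem]{Example}

\title[Centralizers in fundamental groups of strata]
{Centralizers and non-positive curvature in fundamental groups of strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15, 20F65, 57K20, 14H15}
\keywords{Quadratic differential, Abelian differential, stratum, line field,
centralizer, biautomatic group}

\begin{document}

\begin{abstract}
We study whether the orbifold fundamental groups of strata of
differentials share the non-positive curvature of mapping class groups.
For Abelian differentials the answer is complete. The group of a
projectivized component is virtually biautomatic, or virtually
semihyperbolic, exactly when the component is hyperelliptic or is one of
$\cH^{\mathrm{odd}}(4)$, $\cH(3,1)$, $\cH^{\mathrm{even}}(6)$. In all
other cases it contains an element none of whose non-zero powers has a
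finitely generated centralizer.

We find the same obstruction in every non-hyperelliptic component of
quadratic differentials of genus $g\geq1$ with $p$ simple poles and
$g+p\geq5$. In this range, Kontsevich's conjecture on quadratic strata
therefore holds only for the hyperelliptic components, and the other
groups are not even quasi-isometric to mapping class groups of punctured
surfaces. This decides the conjecture for all but finitely many
components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli spaces of Abelian and quadratic differentials are stratified
by the orders of the singularities. The connected components of the
strata were classified in \cite{KZ03,Lanneau,ChenMoller}, but their
orbifold fundamental groups are mostly unknown. Kontsevich and Zorich
\cite{KZ97} conjectured that each Abelian component is a $K(\pi,1)$ for
a group $\pi$ commensurable with a mapping class group. The same
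statement for quadratic differentials is attributed to Kontsevich; see
\cite{Lanneau,CHQYa}. It is true in genus zero and for hyperelliptic
components. Three further Abelian components have as their groups the
Artin groups of types $E_6$, $E_7$, $E_8$ modulo their centres
\cite{LM,Giannini,Lonne}. According to \cite{CumplidoParis}, unpublished
work of Hamenst\"adt uses the case $E_6$ to refute the commensurability
prediction. Nevertheless, all the groups just mentioned resemble mapping
class groups in being non-positively curved: they are virtually
biautomatic.

Much has been learned recently. Calderon and Salter
\cite{CalderonSalter} identified the monodromy groups of
non-hyperelliptic Abelian components of genus at least five with framed
mapping class groups. Salter \cite{Salter} proved that the monodromy is
injective when there are many simple zeros. Chen, Huang, Qiu and Yu
\cite{CHQYa,CHQYb} disproved asphericity for many Abelian and quadratic
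strata. Using Salter's theorem, they also showed that the group of the
principal Abelian stratum has infinite-dimensional rational homology for
$g\geq7$ \cite[Theorem~1.2]{CHQYb}. Hence this group is neither combable
nor commensurable with a mapping class group. Non-asphericity alone says
nothing about the fundamental group, and their group-theoretic argument
depends on injectivity of the monodromy. Injectivity is unknown for most
strata and false for some. We are left with the following problem.

\textbf{Which strata have non-positively curved fundamental groups, and
which quadratic strata satisfy Kontsevich's conjecture?}

Our approach comes from the work of Chang and Wu \cite{ChangWu} on
derived Picard groups of graded surfaces. They read the geometry of a
surface from subgroups that are visible in an abstract group, such as
centres and centralizers of twists. They compute these subgroups in the
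stabilizer of a line field, by capping boundary circles and by using
weighted twists about the boundary of a two-holed torus. We apply this
method to the horizontal line field of a differential. The centralizer
of such a weighted twist turns out to be one that no non-positively
curved group can contain.

Throughout, Abelian differentials are holomorphic. Quadratic
differentials have at most simple poles and are not global squares,
unless we call them meromorphic. Singularities are unlabelled, and there
are no marked regular points. For a connected component $\cS$ of a
stratum, put
\[
 \Gamma(\cS)=\pi_1^{\mathrm{orb}}(\cS),\qquad
 \Gbar(\cS)=\pi_1^{\mathrm{orb}}(\cS/\C^*).
\]
Let $\Sigma$ be the underlying surface of a differential in $\cS$, let
$Z$ be its singular set, and let $\eta$ be its horizontal line field on
$\Sigma\setminus Z$. Monodromy gives homomorphisms
\[
 \Gamma(\cS)\longrightarrow\Gbar(\cS)\longrightarrow
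 H_\eta\coloneqq\Stab_{\Mod(\Sigma,Z)}(\eta),
\]
where $H_\eta$ is the stabilizer of the homotopy class of $\eta$. We
denote their composite by $\rho$. An \emph{intermediate group} for $\cS$
is a group $G$ with a factorization $\Gamma(\cS)\to G\to H_\eta$ of
$\rho$. The groups $\Gamma(\cS)$, $\Gbar(\cS)$, $\operatorname{im}\rho$
and $H_\eta$ are examples. We call $\cH^{\mathrm{odd}}(4)$, $\cH(3,1)$
and $\cH^{\mathrm{even}}(6)$ the \emph{Artin components}.

\begin{theoremA}[Theorem~\ref{thm:centralizers}]
Let $\cS$ be a non-hyperelliptic component of one of the following kinds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item Abelian, and not an Artin component;
\item quadratic, of genus $g\geq1$, with $p$ simple poles and $g+p\geq5$.
\end{enumerate}
There is $x\in\Gamma(\cS)$ such that, for every intermediate group $G$
and every $n\neq0$, the centralizer in $G$ of the image of $x^n$ is not
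finitely generated.
\end{theoremA}

The proof bounds the centralizer from two sides and uses no information
on $\ker\rho$. The element $\rho(x)$ is a multitwist whose support cuts
off a two-holed torus $W$. For the upper bound, a finite-index subgroup
of the centralizer acts on $W$ and preserves the line field. We show
that no finitely generated group with this property contains all pushes
of one boundary circle along null-homologous loops. For the lower bound,
we realize all these pushes by loops in $\cS$ that commute with $x$.
They are constructed in the single stratum $\cQ(4,-1^4)$ by a Lefschetz
argument, and then carried to the other components by plumbing.

Semihyperbolic groups have finitely generated centralizers. This class
includes biautomatic, $\mathrm{CAT}(0)$ and hierarchically hyperbolic
groups. We obtain a classification in every genus.

\begin{theoremB}[Theorem~\ref{thm:abelian}]
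Let $\cH$ be a component of a stratum of Abelian differentials of genus
at least two. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gbar(\cH)$ is virtually biautomatic.
\item $\Gbar(\cH)$ is virtually semihyperbolic.
\item $\cH$ is hyperelliptic or an Artin component.
\end{enumerate}
\end{theoremB}

For principal strata with $g\geq7$, the non-combability proved in
\cite{CHQYb} is stronger than the failure of \textup{(ii)}. The point of
Theorem~B is that it covers all signatures and all genera. We next turn
to Kontsevich's conjecture.

\begin{theoremC}[Theorem~\ref{thm:quadratic}]
Let $\cQ$ be a component of a stratum of quadratic differentials of
genus $g\geq1$ with $p$ simple poles, where $g+p\geq5$. The following
are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cQ$ is hyperelliptic.
\item $\Gamma(\cQ)$ or $\Gbar(\cQ)$ is commensurable with the mapping
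class group of a compact oriented surface with marked points, possibly
with boundary.
\item $\Gbar(\cQ)$ is quasi-isometric to the mapping class group of a
closed oriented surface with marked points.
\item $\Gamma(\cQ)$ or $\Gbar(\cQ)$ is virtually semihyperbolic.
\end{enumerate}
In particular, $\cQ$ satisfies Kontsevich's conjecture if and only if it
is hyperelliptic.
\end{theoremC}

Only finitely many quadratic components have $g\geq1$ and $g+p\leq4$. We
do not decide the conjecture for the non-hyperelliptic ones among them.
Example~\ref{ex:F4} shows that the bound $g+p\geq5$ in Theorem~A cannot
be lowered. Table~\ref{tab:summary} collects the conclusions.

\begin{table}[htbp]
\centering\small
\caption{Curvature of the groups $\Gbar(\cS)$}\label{tab:summary}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}X
>{\raggedright\arraybackslash}Xl@{}}
\toprule
\textbf{Component} & \textbf{Group} & \textbf{Result}\\
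\midrule
Hyperelliptic, or genus zero & Virtually biautomatic &
Lemma~\ref{lem:hyperelliptic}\\
\addlinespace
Artin component & Biautomatic & Theorem~B\\
\addlinespace
Any other Abelian component & Not virtually semihyperbolic & Theorem~B\\
\addlinespace
Any other quadratic component with $g+p\geq5$ & Not virtually
semihyperbolic; Kontsevich's conjecture fails & Theorem~C\\
\addlinespace
$\cQ(3,-1^3)$ & Biautomatic & Example~\ref{ex:F4}\\
\bottomrule
\end{tabularx}
\end{table}

Several other ideas are borrowed. Genus-one strata and their double
covers are the source of non-asphericity in \cite{CHQYa,CHQYb}, and
\cite{CHQYb} separates infinitely many orbits by the divisibility of a
lattice vector, as we do in Lemma~\ref{lem:orbits}. Our Lefschetz
argument is in the spirit of \cite{DL,DPS,Salter,CHQYa}, and we claim no
priority for it. The plumbing is an explicit case of the construction in
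\cite{BCGGM}.

Section~\ref{sec:prelim} fixes conventions and states the results we
quote. Section~\ref{sec:criterion} proves the criterion for a
centralizer not to be finitely generated. Section~\ref{sec:loops} builds
the commuting loops, and Section~\ref{sec:classification} deduces
Theorems~A--C. Appendix~\ref{app:lefschetz} contains the Lefschetz
argument.

\section{Preliminaries}\label{sec:prelim}
In this section, we collect what is needed about winding numbers,
components of strata, and centralizers.

\subsection{Line fields and winding numbers}
We use the conventions of \cite{LP} and \cite[Section~2]{ChangWu}. Let
$R$ be a compact connected oriented surface with non-empty boundary.
Homotopy classes of line fields on $R$ form a torsor under $H^1(R;\Z)$.
The winding number $\omega_\eta(c)$ of an oriented curve is counted in
half-turns. If $c$ is simple and $c^\vee$ denotes algebraic intersection
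with $c$, then the Dehn twist $T_c$ satisfies
\begin{equation}\label{eq:twist}
 T_c^*\eta-\eta=\omega_\eta(c)\,c^\vee .
\end{equation}
With the boundary orientation, the Poincar\'e--Hopf formula reads
\begin{equation}\label{eq:PH}
 \sum_{B\subset\partial R}\bigl(\omega_\eta(B)+2\bigr)=4-4g(R).
\end{equation}
Suppose that $\eta$ is horizontal for a quadratic differential, and that
$B$ is obtained by deleting a small disc about a point of order $d$.
Then $\omega_\eta(B)=-(d+2)$. An Abelian differential has the same line
field as its square.

Let $\varphi$ be a meromorphic Abelian differential all of whose orders
are even. Its \emph{parity} is the Arf invariant of the quadratic form
with value $\frac12\omega_\eta(c)+1\pmod2$ on a simple curve $c$. This
equals $h^0(\frac12\operatorname{div}\varphi)$ modulo two; see
\cite{KZ03,Boissy}. On a disconnected surface we add the parities of the
components.

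\subsection{Strata and their components}

\begin{theorem}[{\cite{KZ03,Lanneau,ChenMoller}}]\label{thm:components}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item A non-hyperelliptic Abelian component is determined by its
signature and, if all orders are even, by its parity. There is none in
genus two. In genus three, those with even orders have odd parity.
\item A quadratic stratum has at most one non-hyperelliptic component,
unless its signature is $(9,-1)$, $(6,3,-1)$, $(3,3,3,-1)$, $(12)$,
$(9,3)$, $(6,6)$, $(6,3,3)$ or $(3,3,3,3)$.
\end{enumerate}
\end{theorem}

All eight exceptions in \textup{(ii)} have $g+p=4$. We also need two
existence statements. In genus zero, every signature of the correct
degree is realized by a meromorphic differential.

\begin{theorem}\label{thm:existence}
Let $h\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{\cite[Theorems~1.1 and~1.2]{Boissy}} Let $\kappa$ be a
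partition of $2h+6$. There is a meromorphic Abelian differential of
genus $h$ with signature $(\kappa,-4,-4)$. If all entries of $\kappa$
are even, both parities occur.
\item \textup{\cite[Th\'eor\`emes~1.1 and~1.2]{GT}} Let $\kappa$ be a
tuple of non-zero integers, each at least $-1$, with sum $4h+16$. There
is a meromorphic quadratic differential of genus $h$ with signature
$(\kappa,-8,-3,-3,-3,-3)$.
\end{enumerate}
\end{theorem}

Artin groups of spherical type are biautomatic \cite{Charney}.
Biautomaticity passes to finite-index subgroups, and to quotients by
central subgroups \cite{Mosher}.

\begin{lemma}\label{lem:hyperelliptic}
Let $\cS$ be a hyperelliptic component or a stratum of genus zero. Then
$\cS$ is an orbifold $K(\pi,1)$. For some $N$, the groups $\Gamma(\cS)$
and $\Gbar(\cS)$ contain with finite index the pure braid group
$P_{N-1}$ and the group $\PMod(\Sigma_{0,N})$, respectively. Both are
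virtually biautomatic.
\end{lemma}

\begin{proof}
This is well known. A genus-zero stratum with $N$ labelled singularities
is $\mathcal M_{0,N}\times\C^*$. A hyperelliptic component consists of
double covers of such differentials, branched at prescribed
singularities \cite{KZ03,Lanneau}. The family of these covers gives a
finite orbifold covering $\mathcal M_{0,N}\times\C^*\to\cS$, after
extracting a square root of the second coordinate in the Abelian case.
It descends to a finite covering $\mathcal M_{0,N}\to\cS/\C^*$. Finally,
$\mathcal M_{0,N}$ is aspherical,
$P_{N-1}\cong\PMod(\Sigma_{0,N})\times\Z$, and the second factor is
central.
\end{proof}

\subsection{Centralizers and non-positive curvature}
We say that a group has \emph{property} (FC) if each of its elements has
a positive power with finitely generated centralizer.

\begin{lemma}\label{lem:FC}
Property \textup{(FC)} is invariant under commensurability. If $N$ is a
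finite normal subgroup of $G$, then $G$ has \textup{(FC)} if and only if
$G/N$ does. The following groups have \textup{(FC)}:
\begin{enumerate}[label=\textup{(\roman*)}]
\item semihyperbolic groups, and in particular biautomatic,
$\mathrm{CAT}(0)$ and hierarchically hyperbolic groups;
\item mapping class groups of compact oriented surfaces with marked
points, with or without boundary;
\item finitely generated groups quasi-isometric to the mapping class
group of a closed oriented surface with marked points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_0\leq G$ have finite index. Every element of $G$ has a positive
power in $G_0$, and for $f\in G_0$ the group $C_{G_0}(f)$ has finite
index in $C_G(f)$. Similarly, $C_G(f)$ has finite index in the preimage
of $C_{G/N}(fN)$. This proves the two invariance statements.

Centralizers in semihyperbolic groups are finitely generated
\cite{AlonsoBridson}, \cite[Section~III.$\Gamma$.4]{BH}. The same
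references treat biautomatic and $\mathrm{CAT}(0)$ groups.
Hierarchically hyperbolic groups are semihyperbolic by \cite{HHP}.

For \textup{(ii)}, replace a mapping class by a pure power $f$. Its
centralizer preserves the canonical reduction system, and centralizers
of pseudo-Anosov classes are virtually cyclic \cite{BLM,FM}. A
finite-index subgroup of the centralizer is therefore generated by the
twists about the reducing and boundary curves, the pseudo-Anosov
components of $f$, and the pure mapping class groups of the pieces on
which $f$ is the identity. This subgroup is finitely generated.

A group as in \textup{(iii)} has a quotient by a finite normal subgroup
that is commensurable with a mapping class group
\cite[Theorem~1.2]{BKMM}, except in low complexity, where it is
virtually free. So \textup{(iii)} follows from \textup{(i)} and
\textup{(ii)}.
\end{proof}

\section{Centralizers in line-field stabilizers}\label{sec:criterion}
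In this section, we prove a criterion that applies to any group mapping
to a line-field stabilizer.

Let $W\subset\Sigma\setminus Z$ be a torus with two boundary circles
$\gamma$ and $\delta$. Collapse them to points $e$ and $z$ of a closed
torus $T$, and put
\[
 P=\PMod(T,\{e,z\}),\qquad F=\pi_1(T\setminus\{z\},e),\qquad F'=[F,F].
\]
The group $F$ is free of rank two. Pushing the point $e$ identifies it
with a normal subgroup of $P$, and $P/F\cong\SL_2(\Z)$ \cite{FM}. A
mapping class of $(\Sigma,Z)$ that preserves $W$, $\gamma$ and $\delta$
induces an element of $P$.

\begin{theorem}\label{thm:criterion}
Let $\eta$ be a line field on $\Sigma\setminus Z$ with
$\omega_\eta(\gamma)\neq-2$. Let $\rho\colon G\to H_\eta$ be a
homomorphism and let $x\in G$. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The class $\rho(x)$ is a multitwist. Each of $\gamma$ and $\delta$
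either occurs in it with non-zero exponent or bounds a disc containing
one point of $Z$.
\item Every element of $F'\leq P$ is induced by some $\rho(y)$, where
$y\in C_G(x)$ and $\rho(y)$ preserves $W$, $\gamma$ and $\delta$.
\end{enumerate}
Then $C_G(x^n)$ is not finitely generated for any $n\neq0$.
\end{theorem}

\subsection{The two-holed torus}
Let $P_\eta\leq P$ be the stabilizer of the homotopy class of
$\eta|_W$, and put $m=\omega_\eta(\gamma)+2\neq0$. The cover of
$T\setminus\{z\}$ associated with $F'$ is a plane with a lattice of
punctures. Let $\Pi$ be the set of these punctures. The small positive
loops around them form a basis of its first homology, so that
\begin{equation}\label{eq:basis}
 F'/[F',F']=\Z[\Pi].
\end{equation}
Conjugation by $P$ on $F$ is the natural action on the fundamental
group. It therefore permutes this basis, and $F/F'$ acts simply
transitively on $\Pi$.

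\begin{lemma}\label{lem:orbits}
We have $P_\eta\cap F=F'$, and $P_\eta$ has infinitely many orbits on
$\Pi$.
\end{lemma}

\begin{proof}
Let $\cL$ be the set of homotopy classes of line fields on $W$ with the
same boundary winding numbers as $\eta$. It is a torsor under
$H=H^1(T;\Z)$, on which $P$ acts affinely. Since $F$ acts trivially on
$H$, it acts on $\cL$ by translations.

Let $\alpha\in F$ be a simple nonseparating loop. The push along
$\alpha$ is $T_{\alpha_1}T_{\alpha_2}^{-1}$, where $\alpha_1,\alpha_2$
are parallel to $\alpha$ and bound a pair of pants with $\gamma$. By
\eqref{eq:PH}, their winding numbers differ by $\pm m$. By
\eqref{eq:twist}, the push translates $\cL$ by $\pm m\alpha^\vee$. Apply
this to two standard generators of $F$. The resulting homomorphism
$F\to H$ has kernel $F'$ and image $mH$, which proves the first
assertion.

Let $P_0$ be the stabilizer of an element of $\Pi$. Then $P=FP_0$ and
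$P_0\cap F=F'$. Hence $P_0/F'\cong\SL_2(\Z)$, and this group acts on
$\cL$. Let $j$ be its central element $-I$, and define
\[
 v\colon\cL\longrightarrow H,\qquad v(\theta)=\theta-j\theta .
\]
Since $j$ is central, $v$ is $P_0$-equivariant. The divisibility of
$v(\theta)$ in $H\cong\Z^2$ is therefore constant on $P_0$-orbits.

On the other hand, $v(\theta+u)=v(\theta)+2u$ for $u\in H$. The orbit
$P\eta$ contains $\eta+mH$, whose image under $v$ is $v(\eta)+2mH$. This
coset contains non-zero vectors of arbitrarily large divisibility.
Indeed, if it contains $w\neq0$, then it contains $(1+2mk)w$ for all
$k$. Thus $P_0$ has infinitely many orbits on $P\eta=P/P_\eta$. These
orbits correspond to double cosets, and hence to the orbits of $P_\eta$
on $P/P_0=\Pi$.
\end{proof}

\begin{lemma}\label{lem:not-fg}
No finitely generated subgroup of $P_\eta$ contains $F'$.
\end{lemma}

\begin{proof}
Suppose that $F'\leq C\leq P_\eta$ with $C$ finitely generated. By
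Lemma~\ref{lem:orbits}, the quotient $C/F'$ embeds in $\SL_2(\Z)$. It is
finitely generated and virtually free, hence finitely presented. It
follows that $F'$ is the normal closure in $C$ of finitely many
elements. By \eqref{eq:basis}, the permutation module $\Z[\Pi]$ is then
finitely generated over $\Z[C]$. So $C$ has finitely many orbits on
$\Pi$, contrary to Lemma~\ref{lem:orbits}.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Every element of $\rho(C_G(x^n))$ permutes the curves in the support of
the multitwist $\rho(x)^n$. It also permutes the points of $Z$. By
\textup{(a)}, the oriented curves $\gamma$ and $\delta$ have finite
orbits under this group. Hence the subgroup $C_1\leq C_G(x^n)$ whose
image preserves $W$, $\gamma$ and $\delta$ has finite index.

Restriction to $W$ defines a homomorphism $C_1\to P$. Its image lies in
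$P_\eta$ because $\rho$ takes values in $H_\eta$, and it contains $F'$
by \textup{(b)}. By Lemma~\ref{lem:not-fg}, the group $C_1$ is not
finitely generated. Neither is $C_G(x^n)$.
\end{proof}

\section{Commuting loops in strata}\label{sec:loops}
In this section, we construct loops that satisfy
Theorem~\ref{thm:criterion}. One family of genus-one surfaces supplies
the loops. A fixed meromorphic differential, glued to every member of
the family, selects the stratum.

\begin{definition}\label{def:lower}
A \emph{lower level} is a compact Riemann surface $L$ with a meromorphic
differential $\varphi$ of one of two types.
\begin{enumerate}
\item[(A)] The differential is Abelian and has exactly two poles, both
of order four. Either $L$ is connected, or $L=L_1\sqcup L_2$ with one
pole on each component.
\item[(Q)] The surface is connected and the differential is quadratic,
with one pole of order eight and $\ell$ poles of order three, where
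$0\leq\ell\leq4$. Any other poles are simple.
\end{enumerate}
We write $\kappa(\varphi)$ for the tuple of orders of the zeros and
simple poles of $\varphi$.
\end{definition}

\begin{theorem}\label{thm:plumbing}
Every lower level $(L,\varphi)$ determines a non-hyperelliptic component
$\cS$ for which the conclusion of Theorem~A holds, with the following
invariants.
\begin{enumerate}
\item[\textup{(A)}] The component is Abelian, of signature
$\kappa(\varphi)$. Its genus is $4+g(L)$ if $L$ is connected and
$3+g(L_1)+g(L_2)$ otherwise. If all orders are even, its parity is
opposite to that of $\varphi$.
\item[\textup{(Q)}] The component is quadratic, of genus $1+\ell+g(L)$.
Its signature is $\kappa(\varphi)$ together with $4-\ell$ further simple
poles.
\end{enumerate}
\end{theorem}

\subsection{A family in genus one}
Fix an elliptic curve $E=\C/\Lambda$ with flat coordinate $\zeta$. Let
$U$ be the space of ordered quadruples of distinct points of
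$E\setminus\{0\}$, and put
\[
 s\colon U\longrightarrow E,\quad s(y)=y_1+y_2+y_3+y_4,
 \qquad Y=s^{-1}(0).
\]
The next statement is proved in Appendix~\ref{app:lefschetz}.

\begin{proposition}\label{prop:lefschetz}
The space $Y$ is connected. Its inclusion in $U$ identifies $\pi_1(Y)$
with the kernel of $s_*\colon\pi_1(U)\to H_1(E;\Z)$.
\end{proposition}

For $y\in Y$, let $f_y$ be the elliptic function with simple zeros at
the $y_i$, no pole outside the origin, and expansion
$\zeta^{-4}(1+O(\zeta))$ there. It exists by Abel's theorem. Set
\[
 q_y=\frac{d\zeta^2}{f_y},\qquad
 X_y\colon\ w^2=f_y,\qquad \theta_y=\frac{d\zeta}{w}.
\]
Then $(E,q_y)\in\cQ(4,-1^4)$. The double cover $X_y$ has genus three,
and $\theta_y$ is holomorphic with double zeros at the two points
$z_1,z_2$ above $0$. We label them so that $w\zeta^2=1$ at $z_1$ and
$w\zeta^2=-1$ at $z_2$.

The parity of $\theta_y$ is odd. Indeed, a function with at most simple
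poles at $z_1,z_2$ and no others has the form $a+bw$. Here $a$ has at
most one simple pole on $E$, and $b$ is holomorphic on $E$ with
$b(0)=0$. So the function is constant, and $h^0(z_1+z_2)=1$.

Fix a small round disc $B\subset E$ about $0$. Choose a base point
$y^0\in Y$ whose coordinates are very close to $0$, and an embedded disc
$\Delta\subset B\setminus\{0\}$ containing all four in its interior.

\begin{lemma}\label{lem:trivial-cover}
The cover $X_{y^0}\to E$ is trivial over $E\setminus\Delta$.
\end{lemma}

\begin{proof}
The small lifts of the $y_i$ to $\C$ have sum zero. Hence $f_y$ is a
constant multiple of $\prod_i\sigma(\zeta-y_i)/\sigma(\zeta)^4$, where
$\sigma$ is the Weierstrass function. As $y\to0$, this product tends to
$1$ uniformly on $E\setminus B$. So $f_{y^0}$ has a square root there.
The group $H_1(E\setminus(\Delta\cup\{0\}))$ is generated by
$H_1(E\setminus B)$ and a small loop around $0$, where $f_{y^0}$ has
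even order. Thus the square root extends to $E\setminus\Delta$.
\end{proof}

Collapsing $\Delta$ to a point $e$ identifies
$F=\pi_1(E\setminus\{0\},e)$ with the group of
Section~\ref{sec:criterion}.

\begin{lemma}\label{lem:loops}
There are $\tau\in\pi_1(Y,y^0)$ and, for each $\alpha\in F'$, an element
$b_\alpha\in\pi_1(Y,y^0)$ commuting with $\tau$, with the following
monodromy on $(E;0,y_1,\ldots,y_4)$. The monodromy of $\tau$ is
$T_{\partial\Delta}$. That of $b_\alpha$ preserves $\Delta$ and becomes
the push along $\alpha$ when $\Delta$ is collapsed.
\end{lemma}

\begin{proof}
Shrink $\Delta$ to a tiny round disc by an isotopy of $E\setminus\{0\}$.
We may braid the four points inside this disc and, independently,
translate the disc along a loop. This defines a homomorphism
$F\times P_4\to\pi_1(U,y^0)$. Under $s_*$, the pure braid group $P_4$
maps to zero, and $\alpha\in F$ maps to $4[\alpha]$. Hence
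$F'\times P_4$ maps into $\ker s_*$, which is $\pi_1(Y,y^0)$ by
Proposition~\ref{prop:lefschetz}. Take $\tau$ to be the image of the
full twist and $b_\alpha$ the image of $\alpha$, inverting these loops
if the conventions require it.
\end{proof}

\subsection{Attaching a lower level}
Since $Y$ is an algebraic variety, it has a compact deformation retract
$Y_0$ containing $y^0$. We glue $(L,\varphi)$ to the family over $Y_0$.
The \emph{upper level} is $X_y$ with nodes $z_1,z_2$ in type (A). In
type (Q), it is $E$ with nodes $0,y_1,\ldots,y_\ell$. Match the nodes
with the higher-order poles of $\varphi$, assigning the pole of order
eight to $0$ in type (Q).

By the normal forms for poles \cite[Section~6]{Strebel}, there are
coordinates $v$ on $L$ as follows. At a pole of order four, $\varphi$
equals
\begin{equation}\label{eq:pole}
 -\bigl(v^{-4}+r_iv^{-1}\bigr)\,dv,\qquad i=1,2.
\end{equation}
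The residue theorem gives $r_2=-r_1$. At the pole of order eight,
$\varphi$ is the square of the form \eqref{eq:pole} for some constant
$r_1$. At a pole of order three, $\varphi=v^{-3}dv^2$.

Put $h=-\wp'/2=\zeta^{-3}+O(\zeta)$. For small $t\in\C$, define
\[
 \theta_{y,t}=(1+t^3r_1h)\,\theta_y,\qquad
 q_{y,t}=(1+t^3r_1h)^2q_y .
\]
The form $\theta_{y,t}$ has residue $t^3r_i$ at $z_i$. The projection
identifies a neighbourhood of $z_1$ with one of $0\in E$, and there
$q_{y,t}=\theta_{y,t}^2$.

There is a unique coordinate $u=\pm\zeta+O(\zeta^2)$ at $z_i$ with
$\theta_y=u^2du$, the sign being positive for $i=1$ and negative for
$i=2$. At $y_i$ there is a unique coordinate $u$ with
$q_{y,t}=u^{-1}du^2$. These coordinates depend continuously on the
parameters. By compactness of $Y_0$, there is $\varepsilon>0$ such that
they are all defined on disjoint discs $|u|<3\varepsilon$ for small $t$.
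We take $\varepsilon$ so small that, for $y=y^0$, the disc about $0$
misses $\Delta$ and the discs about the $y_i$ lie in $\Delta$.

\begin{lemma}\label{lem:annulus}
For small $t$, there is a holomorphic coordinate $\tilde u$ on a
neighbourhood of the circle $|u|=\varepsilon$ about $z_i$ such that
\[
 \theta_{y,t}=\bigl(\tilde u^2+t^3r_i\tilde u^{-1}\bigr)\,d\tilde u .
\]
It depends continuously on $(y,t)$ and equals $u$ for $t=0$.
\end{lemma}

\begin{proof}
On the disc, $\theta_{y,t}=(u^2+t^3r_iu^{-1})\,du+dk$, where $k$ is
holomorphic, $k(0)=0$, and $k=O(t^3)$ uniformly in $y$. On the annulus
$\varepsilon/2\leq|u|\leq2\varepsilon$, consider the equation
\[
 \tfrac13\tilde u^3+t^3r_i\log(\tilde u/u)=\tfrac13u^3+k(u).
\]
For $t=0$ it has the solution $\tilde u=u$, where its derivative in
$\tilde u$ is $u^2\neq0$. The implicit function theorem gives a unique
nearby solution for small $t$. It is uniformly close to $u$, hence a
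coordinate on a smaller annulus. Differentiating the equation proves the
formula.
\end{proof}

Fix a small $t_0>0$ and let $|t|=t_0$. At $z_1,z_2$, or at $0$, delete
the inside of the circle $|\tilde u|=\varepsilon$. Delete the disc
$|v|<t_0/\varepsilon$ about the matching pole of $L$, and glue collars
by $\tilde uv=t$. At a node $y_i$, delete the discs $|u|<\varepsilon$
and $|v|<t_0^6/\varepsilon$, and glue by $uv=t^6$. Substitution gives
\begin{align*}
 -t^3\bigl(v^{-4}+r_iv^{-1}\bigr)\,dv
 &=\bigl(\tilde u^2+t^3r_i\tilde u^{-1}\bigr)\,d\tilde u
 &&\text{if }\tilde uv=t,\\
 t^6v^{-3}dv^2&=u^{-1}du^2&&\text{if }uv=t^6.
\end{align*}
Thus $\theta_{y,t}$ glues to $t^3\varphi$ in type (A), and $q_{y,t}$
glues to $t^6\varphi$ in type (Q).

The function $h$ is uniformly bounded on the retained part of the upper
level. So $1+t^3r_1h$ has no zero there when $t_0$ is small. The glued
differential therefore has the signature and genus stated in
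Theorem~\ref{thm:plumbing}. In type (Q) it is not a square, since a
small circle about $y_1$ has odd winding number.

We have obtained a continuous family over the connected space
$Y_0\times\{|t|=t_0\}$. It lies in a single component $\cS$ and defines
a homomorphism
\begin{equation}\label{eq:Phi}
 \Phi\colon\pi_1(Y,y^0)\times\Z\longrightarrow\Gamma(\cS).
\end{equation}

\subsection{The monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:plumbing}]
The gluing circles vary continuously in the family, so the monodromy of
$\Phi$ preserves each of them. Cut along these circles and collapse the
new boundary components to marked points. The monodromy of $\Phi(b,k)$
is then trivial on $L$. On the upper level it is the monodromy of
$b\in\pi_1(Y)$. The kernel of this cutting operation consists of the
multitwists about the gluing circles \cite[Section~3.6]{FM}.

In type (Q), let $\delta$ be the gluing circle about $0$, let
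$\gamma=\partial\Delta$, and let $W\subset E$ be the two-holed torus
that they bound. In type (A), Lemma~\ref{lem:trivial-cover} gives two
sheets over $E\setminus\Delta$. Let $W$ be the sheet containing $z_1$,
with the disc about $z_1$ deleted. Its boundary consists of the gluing
circle $\delta$ and a lift $\gamma$ of $\partial\Delta$. Denote the
other lift by $\gamma'$. In both types $W$ contains no singularity, and
$\omega_\eta(\delta)=-6$. Formula~\eqref{eq:PH} gives
$\omega_\eta(\gamma)=2$.

In type (Q), the monodromies of $\tau$ and $b_\alpha$ on the upper level
are those of Lemma~\ref{lem:loops}. In type (A), they are the lifts of
these classes that fix $z_1$ and $z_2$. Such a lift preserves each sheet
over $E\setminus\Delta$, and the lift of $T_{\partial\Delta}$ is
$T_\gamma T_{\gamma'}$. Consequently, in both types:
\begin{itemize}
\item $\rho\Phi(\tau,0)$ is $T_\gamma$, respectively
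$T_\gamma T_{\gamma'}$, times a multitwist about the gluing circles;
\item $\rho\Phi(b_\alpha,0)$ preserves $W$, $\gamma$ and $\delta$, and
induces $\alpha\in F'\leq P$.
\end{itemize}

The loop in $t$ rotates the identification $\tilde uv=t$ once. Hence
$\rho\Phi(1,1)$ is a multitwist about the gluing circles in which
$\delta$ has exponent $\pm1$. Each component of $L$ contains a zero of
$\varphi$. So no piece of the complement of the curves in question is an
annulus without marked points, and the curves are pairwise non-isotopic.
The curve $\gamma$ is essential, and $\delta$ is essential unless it
bounds a disc with one marked point. For a suitable $k\in\{0,1\}$, the
element
\[
 x=\Phi(\tau,k)
\]
therefore satisfies condition~\textup{(a)} of
Theorem~\ref{thm:criterion}. It commutes with every $\Phi(b_\alpha,0)$
by Lemma~\ref{lem:loops} and \eqref{eq:Phi}, which gives
condition~\textup{(b)}. Both conditions pass to the image of $x$ in any
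intermediate group. Theorem~\ref{thm:criterion} now yields the
conclusion of Theorem~A.

In particular, $\Gamma(\cS)$ does not have (FC). By
Lemmas~\ref{lem:hyperelliptic} and~\ref{lem:FC}, the component $\cS$ is
not hyperelliptic.

It remains to compute the parity in type (A). Take symplectic systems of
curves on the upper level and on $L$. If $L$ is connected, add $\delta$
and a dual curve disjoint from the others. This gives a symplectic basis
of the glued surface. The first system contributes the parity of
$\theta_y$, which is odd, and the second contributes the parity of
$\varphi$. The last pair contributes zero, because
$\frac12\omega_\eta(\delta)+1=-2$ is even.
\end{proof}

\section{Classification of the components}\label{sec:classification}
In this section, we choose a lower level for each component in
Theorem~A and then derive Theorems~B and~C.

\begin{theorem}\label{thm:centralizers}
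Let $\cS$ be a non-hyperelliptic component that is either Abelian and
not an Artin component, or quadratic with $g\geq1$ and $g+p\geq5$. There
is $x\in\Gamma(\cS)$ such that no non-zero power of $x$ has finitely
generated centralizer in any intermediate group. In particular, no
intermediate group has \textup{(FC)}.
\end{theorem}

\begin{proof}
Let $\kappa$ be the signature of $\cS$. The components produced by
Theorem~\ref{thm:plumbing} are non-hyperelliptic. By
Theorem~\ref{thm:components}, it suffices to find a lower level giving
the signature $\kappa$ and, for an Abelian signature with even entries,
the parity of $\cS$.

Suppose first that $\cS$ is quadratic. Put $\ell=\min\{4,g-1\}$. The
hypothesis $g+p\geq5$ gives $p\geq4-\ell$. Delete $4-\ell$ entries equal
to $-1$ from $\kappa$, and call the result $\kappa'$. We need a
meromorphic quadratic differential of genus $g-1-\ell$ with
singularities $\kappa'$, one pole of order eight, and $\ell$ poles of
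order three. The degree is correct, since
\[
 (4g-4)+(4-\ell)-8-3\ell=4(g-1-\ell)-4.
\]
For $g\leq5$ the required genus is zero. For $g\geq6$ we have $\ell=4$,
and Theorem~\ref{thm:existence}\,(ii) applies.

Now suppose that $\cS$ is Abelian. There are four cases.

\emph{Genus at least five.} Take $L$ connected, of genus $g-4$ and
signature $(\kappa,-4,-4)$. By Theorem~\ref{thm:existence}\,(i), it
exists, with either parity when all entries of $\kappa$ are even.

\emph{Genus four, with odd parity or with a zero of odd order.} Take
$L=\PP^1$ with signature $(\kappa,-4,-4)$. When its parity is defined it
is even, so the glued surface has odd parity.

\emph{Genus four, with even parity.} Since $\cH^{\mathrm{even}}(6)$ is
excluded, $\kappa$ is $(4,2)$ or $(2,2,2)$. Let $L_2=\PP^1$ with
signature $(2,-4)$, and let $L_1$ be an elliptic curve. In the first
case, give $L_1$ a differential with divisor $4[a]-4[0]$, where $a$ has
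order two. In the second, use the divisor $2[a]+2[-a]-4[0]$, where
$2a\neq0$. Half of either divisor is principal, so $L_1$ has odd parity.
The glued surface has even parity.

\emph{Genus three.} Since $\cH^{\mathrm{odd}}(4)$ and $\cH(3,1)$ are
excluded, $\kappa$ is $(2,2)$, $(2,1,1)$ or $(1,1,1,1)$. Take $L_1$ and
$L_2$ to be spheres, each of signature $(2,-4)$ or $(1,1,-4)$.
\end{proof}

\subsection{Abelian differentials}

\begin{theorem}\label{thm:abelian}
Let $\cH$ be an Abelian component of genus at least two. If $\cH$ is
hyperelliptic or an Artin component, then $\Gbar(\cH)$ is virtually
biautomatic. Otherwise it is not virtually semihyperbolic.
\end{theorem}

\begin{proof}
The hyperelliptic case is Lemma~\ref{lem:hyperelliptic}. For
$\cH^{\mathrm{odd}}(4)$, $\cH(3,1)$ and $\cH^{\mathrm{even}}(6)$, the
group $\Gbar(\cH)$ is the Artin group of type $E_6$, $E_7$ and $E_8$,
respectively, modulo its centre \cite{LM,Giannini,Lonne}. It is
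biautomatic by \cite{Charney,Mosher}. In every other case, $\Gbar(\cH)$
fails (FC) by Theorem~\ref{thm:centralizers}, and Lemma~\ref{lem:FC}
applies.
\end{proof}

Biautomatic groups are semihyperbolic, so this proves Theorem~B.

\subsection{Quadratic differentials}

\begin{theorem}\label{thm:quadratic}
Let $\cQ$ be a quadratic component with $g\geq1$ and $g+p\geq5$. If
$\cQ$ is hyperelliptic, then it satisfies Kontsevich's conjecture and
conditions \textup{(ii)--(iv)} of Theorem~C. Otherwise it satisfies none
of them.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:hyperelliptic}, since
$P_{N-1}$ has finite index in the mapping class group of a disc with
$N-1$ marked points. If $\cQ$ is not hyperelliptic, then neither
$\Gamma(\cQ)$ nor $\Gbar(\cQ)$ has (FC), by
Theorem~\ref{thm:centralizers}. By Lemma~\ref{lem:FC}, each of
\textup{(ii)--(iv)} would give (FC) for one of these groups. Finally,
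Kontsevich's conjecture for $\cQ$ includes condition \textup{(ii)}.
\end{proof}

\begin{example}\label{ex:F4}
The conclusion of Theorem~A fails for the non-hyperelliptic stratum
$\cQ(3,-1^3)$, where $g+p=4$. A differential in this stratum has the
form $d\zeta^2/\mathsf y$, where $\mathsf y$ is an elliptic function
with one triple pole and simple zeros. After rescaling, $\mathsf y$
satisfies a Weierstrass equation
\[
 \mathsf y^2+a_1\mathsf x\mathsf y+a_3\mathsf y
 =\mathsf x^3+a_4\mathsf x+a_6 .
\]
The coefficients are unique up to the action of $\C^*$ with weights
$(1,3,4,6)$. Thus the projectivized stratum is $[V/\C^*]$, where
$V\subset\C^4$ is the set on which the curve is smooth and transverse to
the line $\mathsf y=0$. This is the discriminant complement of the
boundary singularity $F_4$. Its fundamental group is the Artin group of
type $F_4$ \cite{Arnold}. Therefore $\Gbar(\cQ(3,-1^3))$ is a central
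quotient of this Artin group. It is biautomatic, and all its
centralizers are finitely generated.
\end{example}

\appendix
\section{The fibre of the sum map}\label{app:lefschetz}

This appendix proves Proposition~\ref{prop:lefschetz}.
Section~\ref{app:local} treats the linear model at the origin, and
Section~\ref{app:global} passes to the elliptic curve. We call a map a
\emph{$\pi_1$-equivalence} if it induces a bijection on path components
and an isomorphism on the fundamental group at every base point.

\subsection{The linear model}\label{app:local}
Let $M\subset\C^4$ be the complement of the ten hyperplanes $y_i=0$ and
$y_i=y_j$, and put $s=y_1+\cdots+y_4$. A \emph{flat} is an intersection
of some of these hyperplanes. Every non-zero flat contains a vector
$\sum_{i\in I}e_i$ with $I\neq\varnothing$, on which $s$ takes the value
$|I|$. Hence
\begin{equation}\label{eq:generic}
 s\text{ does not vanish identically on any non-zero flat.}
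\end{equation}

We use the Lefschetz theorem in the following form \cite{HammLe,Dimca}.
Let $n\geq3$, and let $\mathcal A$ be a hyperplane arrangement in
$\PP^n$. If a hyperplane $H$ contains no non-empty intersection of
members of $\mathcal A$, then the inclusion
$H\setminus\bigcup\mathcal A\to\PP^n\setminus\bigcup\mathcal A$ is a
$\pi_1$-equivalence.

\begin{lemma}\label{lem:linear}
For every $t\in\C$, the inclusion $M\cap\{s=t\}\to M$ is a
$\pi_1$-equivalence.
\end{lemma}

\begin{proof}
For $t=0$, apply the Lefschetz theorem to $\PP M\subset\PP^3$ and the
plane $s=0$. This is allowed by \eqref{eq:generic}. The coordinate $y_1$
identifies $M$ with $\PP M\times\C^*$, compatibly with the section.

For $t\neq0$, view $M$ as an arrangement complement in $\PP^4$ by adding
the hyperplane at infinity. The closure of $\{s=t\}$ contains the
closure of no flat, since it misses the origin. By \eqref{eq:generic},
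it contains no non-empty intersection at infinity. The Lefschetz theorem
applies again.
\end{proof}

\subsection{Passage to the elliptic curve}\label{app:global}
Consider
\[
 \widetilde{E^4}=\{(y,t)\in E^4\times\C:\ s(y)=t\bmod\Lambda\}.
\]
The projection $\tilde s$ to $\C$ is proper. Let
$\Ut\subset\widetilde{E^4}$ be the preimage of $U$. The homomorphism
$s_*$ is onto, as one sees by moving a single point. So $\Ut$ is the
connected cover of $U$ with fundamental group $\ker s_*$. For
$R\subset\C$, write $\Ut_R=\Ut\cap\tilde s^{-1}(R)$. Then
$Y=\Ut_{0}$.

Stratify $\widetilde{E^4}$ by the preimages of the subtori $y_i=0$ and
$y_i=y_j$ and their intersections. By \eqref{eq:generic}, $\tilde s$ is
a submersion on every stratum other than the points
$o_\lambda=(0,\lambda)$ with $\lambda\in\Lambda$. Thom's first isotopy
lemma \cite{GM} shows that $\Ut$ is a fibre bundle over
$\C\setminus\Lambda$.

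\begin{lemma}\label{lem:disc}
Let $D$ be a sufficiently small closed disc centred at
$\lambda\in\Lambda$. For every $t\in D$, the inclusion $\Ut_t\to\Ut_D$
is a $\pi_1$-equivalence.
\end{lemma}

\begin{proof}
After a deck transformation we may assume $\lambda=0$. Let $\mathbb B$
be a small closed ball about $o_0$. In linear coordinates,
$\Ut\cap\mathbb B=M\cap\mathbb B$ and $\tilde s=s$. By
\eqref{eq:generic}, the hyperplane $s=0$ meets each flat in a linear
subspace transverse to $\partial\mathbb B$. So, for $D$ small, $\tilde s$
is a submersion over $D$ on the intersection of every stratum with
$\partial\mathbb B$. Put
\[
 I=\Ut_D\cap\mathbb B,\qquad
 O=\Ut_D\setminus\operatorname{int}\mathbb B,
\]
and let $I_t$ be the fibre of $I$ over $t$. By the isotopy lemma, the
pair $(O,O\cap I)$ is a product over $D$. Hence $\Ut_D$ deformation
retracts onto $\Ut_t\cup I$, and $\Ut_t\cap I=I_t$. By van Kampen's
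theorem, it suffices to show that $I_t\to I$ is a $\pi_1$-equivalence.

The set $\mathbb B\cap s^{-1}(D)$ is a compact convex neighbourhood of
the origin, and $M$ is invariant under scaling. Thus $I\to M$ and
$I_0\to M\cap\{s=0\}$ are homotopy equivalences. For $t\neq0$, division
by $t$ identifies $I_t$ with the intersection of $M\cap\{s=1\}$ with a
ball. The radius of this ball tends to infinity as $t\to0$. An affine
arrangement complement deformation retracts onto its intersection with
any sufficiently large ball. After shrinking $D$, the map
$I_t\to M\cap\{s=t\}$ is therefore a homotopy equivalence for all
$t\in D$. Lemma~\ref{lem:linear} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lefschetz}]
Let $R\subset\C$ be a bounded open rectangle with sides parallel to the
axes. We show that $\Ut_t\to\Ut_R$ is a $\pi_1$-equivalence for all
$t\in R$, by induction on $|R\cap\Lambda|$.

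If $R$ contains no lattice point, then $\Ut_R$ is a product. If it
contains one, choose a disc $D\subset R$ about it as in
Lemma~\ref{lem:disc}. Local triviality away from the lattice shows that
$\Ut_D\to\Ut_R$ is a homotopy equivalence. It also transports any fibre
over $R\setminus D$ to a fibre over $\partial D$. So the claim follows
from Lemma~\ref{lem:disc}.

Otherwise write $R=R_1\cup R_2$, where the rectangles $R_i$ contain
fewer lattice points and $R_1\cap R_2$ is a rectangle containing none.
By induction, both maps $\Ut_{R_1\cap R_2}\to\Ut_{R_i}$ are
$\pi_1$-equivalences. By van Kampen's theorem, so are the maps
$\Ut_{R_i}\to\Ut_R$. This proves the claim.

Exhausting $\C$ by rectangles, we find that $Y=\Ut_0\to\Ut$ is a
$\pi_1$-equivalence. Since $\Ut$ is connected with fundamental group
$\ker s_*$, the proposition follows.
\end{proof}

\end{document}
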